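# Learning Convex Sets under Product Distributions: Three Points Suffice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the problem of learning an arbitrary convex set in $\mathbb R^n$ from examples with independent, identically distributed coordinates. We prove that if the common law has a finite fourth moment and at least three points in its support, then the problem can be solved in time $2^{\tilde O(\sqrt n)}$, even with arbitrary labels, and that $2^{\Omega(\sqrt n)}$ examples are necessary. For $\{-1,0,1\}^n$ this closes a gap left open by Black, Blais and Harms. For the solid cube it improves a bound of $2^{\tilde O(n)}$. The proof uses a count of boundary crossings along lines that resembles one from the theory of pricing with strategic buyers. A related count determines the maximal Gaussian surface area of parallel sets up to a constant factor.

## 1. Introduction

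Learning a convex set is a basic problem in high-dimensional statistics. A learner observes independent copies of a pair $(\boldsymbol Y,B)$, where $\boldsymbol Y\in\mathbb R^n$ is a feature vector and $B\in\{0,1\}$ is a label. Its goal is to output a classifier $h$ satisfying
$$
\mathbb P(h(\boldsymbol Y)\ne B)\le \inf_{K\text{ convex}}\mathbb P(\mathbb 1_K(\boldsymbol Y)\neq B)+\varepsilon. \tag{1}
$$
Convex sets have infinite VC dimension for $n\ge2$, so some assumption on the law of $\boldsymbol Y$ is needed.

The classical approach to (1) is to bound the surface area of $K$ and deduce that $\mathbb 1_K$ is close to a polynomial whose degree is about the square of that area. Every convex set has Gaussian surface area $O(n^{1/4})$ (Ball 1993). Klivans et al. (2008) used this to solve (1) in time $2^{\tilde O(\sqrt n)}$ for Gaussian features and fixed $\varepsilon$.

This approach breaks down on the simplest non-Gaussian distributions.

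**Example 1.** Let $\boldsymbol Y$ be uniform on $[-1,1]^n$. The cube $[-1+\frac1n,1-\frac1n]^n$ has surface area $n(1-\frac1n)^{n-1}\ge n/e$ with respect to the law of $\boldsymbol Y$, which is too large to be useful. If $\boldsymbol Y$ is uniform on $\{-1,1\}^n$, then every subset of the support is cut out by a convex set, and $2^{\Omega(n)}$ examples are necessary.

Black et al. (2024) studied the first discrete case in which convexity is a restriction, the uniform distribution on $\{-1,0,1\}^n$. They showed that the sample complexity lies between $2^{\Omega(\sqrt n)}$ and $2^{\tilde O(n^{3/4})}$, and left its order open.

In this note we settle that problem and its analogue for every marginal law with a finite fourth moment. The answer is a *dichotomy*. Laws on two points require $2^{\Omega(n)}$ examples, and all laws with larger support have complexity $2^{\tilde\Theta(\sqrt n)}$. The upper and lower bounds differ by a factor of order $\log n$ in the exponent, which we do not remove.

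Our proof resembles an argument of Chen et al. (2024). In their pricing problem, the buyers who can manipulate their way to a low price form a union of boxes, over which one has no control. They round to a grid and slide a box along lines. Once the box picks up a low price, it retains that price for many steps. Each line therefore carries few boundary events, however complicated the union is, and averaging over lines gives a probability bound.

The complement of a convex set is also an uncontrolled union, this time of half-spaces. We apply a similar count to random lines along which the coordinates make fair bets. A half-space that captures such a line retains it with a probability that decays slowly, and this is enough.

**Organization.** In §2 we state Theorem 1, on noise sensitivity, and Theorem 2, on learning. We prove them in §3 and §4, and §5 contains the proofs omitted from §3. Appendix A examines the assumptions. Appendix B replaces half-spaces by balls of finite radius. Vectors are bold, and all sets are Borel.

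**Related Literature.** For general continuous product distributions, including the solid cube, the best bound for (1) that we know of is the $2^{\tilde O(n)}$ of Harms and Yoshida (2022), who also round to a sampled grid. Kane (2014) bounds the noise sensitivity of intersections of half-spaces in terms of their number, which is unlimited here. The route from noise sensitivity to learning follows Kalai et al. (2008), Blais et al. (2010) and Feldman et al. (2020).

The closest work is Black et al. (2024). The idea of walking outward in $\{-1,0,1\}^n$ and controlling crossings by a fluctuation identity is theirs. Their walk moves one coordinate at a time and bounds the total influence by $\tilde O(n^{3/4})$. They also show that the influence can be $\Omega(n^{3/4})$, so this quantity cannot give the exponent $\sqrt n$. We move blocks of coordinates, in the spirit of Peres (2004). We also introduce a decomposition of the marginals that makes such a walk available for general laws, including laws with no symmetry.

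## 2. Problem Setting and Main Result

### 2.1. Problem Setting

Let $\boldsymbol Y$ have independent coordinates with laws $\mu_1,\dots,\mu_n$. Obtain $\boldsymbol Y^\delta$ by redrawing each coordinate of $\boldsymbol Y$ independently with probability $\delta$. The *noise sensitivity* of a set $K$ is
$$
\mathrm{NS}_\delta(K)\triangleq\mathbb P\big(\mathbb 1_K(\boldsymbol Y)\neq\mathbb 1_K(\boldsymbol Y^\delta)\big).
$$
An *agnostic learner* is an algorithm that satisfies (1), in expectation over its sample, for every joint law of $(\boldsymbol Y,B)$ with the given law of $\boldsymbol Y$.

### 2.2. Main Result

We use three assumptions.

**Assumption 1.** The coordinates of $\boldsymbol Y$ are independent with a common law $\mu$.

**Assumption 2.** $\mu$ has a finite fourth moment.

**Assumption 3.** The support of $\mu$ contains at least three points.

The law $\mu$ may be discrete, continuous or singular. Appendix A shows that none of the three assumptions can simply be dropped.

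**Theorem 1.** *Under Assumptions 1–3, there are constants $C<\infty$ and $\kappa\in(0,\frac12]$, depending only on $\mu$, such that*
$$
\mathrm{NS}_\delta(K)\le C\,(\delta\sqrt n)^{\kappa}\tag{2}
$$
*for all $n$, all $\delta\in(0,1]$ and all convex $K\subseteq\mathbb R^n$. If $\mu$ is uniform on $\{-1,0,1\}$, one can take $\kappa=\frac12$.*

*Moreover, (2) holds with $\kappa=\frac12$ and an absolute constant $C$ whenever the coordinates are independent with unimodal densities. These densities may differ and need not have any moments.*

The total influence is $\sum_i\mathbb P(\text{redrawing coordinate }i\text{ changes }\mathbb 1_K)$, and it is at most $e\,n\,\mathrm{NS}_{1/n}(K)$. Hence convex sets in $\{-1,0,1\}^n$ have influence $O(n^{3/4})$. This matches the example of Black et al. (2024) without a logarithmic loss, and shows that $\kappa=\frac12$ is optimal there. We do not know the best $\kappa$ for general $\mu$.

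**Theorem 2.**

*(a) In each setting of Theorem 1 and for $\varepsilon\in(0,\frac12)$, there is an agnostic learner with running time and sample size*
$$
(n/\varepsilon)^{O(\sqrt n\,\varepsilon^{-1/\kappa}\log(1/\varepsilon))}.
$$
*It needs no knowledge of the marginals beyond $C$ and $\kappa$.*

*(b) Under Assumptions 1–3, there are $c,\varepsilon_0>0$ such that the following holds for large $n$. Any algorithm that learns every convex set to error $\varepsilon_0$ with probability at least $\frac12$ uses at least $2^{c\sqrt n}$ noiseless examples or membership queries.*

## 3. Proof of Theorem 1

A *lottery* is a probability law on $\mathbb R$ with a finite mean. A family of lotteries is *$\kappa$-fair* if
$$
\mathbb P\Big(\sum_i a_i(X_i-\mathbb EX_i)\ge0\Big)\ge\kappa
$$
for all real $a_i$ and all finite collections of independent $X_i$ with laws in the family. For example, the lotteries that are symmetric about their means form a $\frac12$-fair family.

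We write each marginal as an equal mixture of the position before a bet and the position after it.

**Definition 1.** Let $\Lambda$ be a random lottery with mean $Z$, and let $X$ have conditional law $\Lambda$ given $\Lambda$. For $\lambda\in(0,1]$, we call $(\Lambda,Z,X)$ a *$\lambda$-split* of $\mu$ if

1. $\mu$ is the average of the laws of $Z$ and $X$, and
2. $\mathbb E(g(X)-g(Z))^2\ge2\lambda\operatorname{Var}_\mu(g)$ for every $g\in L^2(\mu)$.

Theorem 1 follows by combining the next two propositions.

**Proposition 1.** *Under Assumptions 2 and 3, $\mu$ has a $\lambda$-split with lotteries in a $\kappa$-fair family, for some $\lambda>0$ and $\kappa\in(0,\frac12]$. The lotteries can be taken symmetric if $\mu$ is uniform on $\{-1,0,1\}$. Every law with a unimodal density has a $\frac1{16}$-split with symmetric lotteries.*

**Proposition 2.** *Suppose each $\mu_i$ has a $\lambda$-split with lotteries in a common $\kappa$-fair family, where $\kappa\le\frac12$. Then, for an absolute constant $C_0$ and every convex $K$,*
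$$
\mathrm{NS}_\delta(K)\le \frac{C_0}{\kappa}\Big(\frac{\delta\sqrt n}{\lambda}\Big)^\kappa .
$$

Proposition 1 is proved in §5.1, and Proposition 2 in §3.1.

### 3.1. Proof of Proposition 2

By inner regularity, $K$ contains compact sets of nearly the same probability. Their convex hulls are compact subsets of $K$. We may therefore assume that $K$ is compact and nonempty. Write $f\triangleq\mathbb 1_K$. We may also assume that $\eta\triangleq\delta/\lambda\le\frac12$, since otherwise the bound is trivial.

Let $(\Lambda_i,Z_i,X_i)$, $i\in[n]$, be independent splits of the marginals. For $I\subseteq[n]$, define the point $\boldsymbol Y(I)$ by
$$
Y_i(I)\triangleq\begin{cases}X_i&\text{if } i\in I,\\ Z_i&\text{if } i\notin I.\end{cases}
$$
Thus $I$ is the set of coordinates whose bets have been settled. All random index sets below are independent of the splits.

Let $F$ be a uniformly random subset of $[n]$. Obtain $F'$ by changing the membership of each index independently with probability $\eta$. By property 1 of a split, $\boldsymbol Y(F)$ and $\boldsymbol Y(F')$ both have the law of $\boldsymbol Y$. Property 2 gives the following comparison, proved in §5.2.

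**Lemma 1.** $\mathrm{NS}_{\delta}(K)\le\mathbb P\big(f(\boldsymbol Y(F))\ne f(\boldsymbol Y(F'))\big)$.

For a uniformly random pair of disjoint sets $I,J$ of sizes $\ell$ and $k$, let
$$
q(\ell,k)\triangleq\mathbb P\big(f(\boldsymbol Y(I))\neq f(\boldsymbol Y(I\cup J))\big).
$$
The next proposition, proved in §3.2, says that this probability is small for most $\ell$.

**Proposition 3.** *Let $1\le k\le n$, and let $(w_0,\dots,w_{n-k})$ be a unimodal probability vector with largest entry $w^*$. Then*
$$
\sum_\ell w_\ell\, q(\ell,k)\le\frac6\kappa\,(kw^*)^\kappa .
$$

We apply it to $I=F\cap F'$ and $J=F\setminus F'$. Given their sizes, these sets are uniformly distributed. Given $|J|=k$, the size of $I$ is binomial with parameters $n-k$ and $\frac{1-\eta}{2-\eta}\in[\frac13,\frac12]$. This law is unimodal, and for $k\le n/2$ its largest atom is $O(1/\sqrt n)$. Hence, for an absolute constant $C_1$,
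$$
\mathbb P\big(f(\boldsymbol Y(F\cap F'))\ne f(\boldsymbol Y(F))\ \big|\ |J|=k\big)\le\frac{C_1}{\kappa}\Big(\frac k{\sqrt n}\Big)^\kappa .
$$
The same bound holds trivially for $k=0$ and for $k>n/2$.

Since $\mathbb E|J|=\eta n/2$, Jensen's inequality bounds the unconditional probability by $(C_1/\kappa)(\eta\sqrt n)^\kappa$. By symmetry, this also holds with $F$ and $F'$ exchanged. Adding the two bounds and applying Lemma 1 proves Proposition 2. ∎

### 3.2. Proof of Proposition 3

We first count the boundary crossings on one line, and then average over lines.

Fix $\ell\ge0$ and $m\ge1$ with $\ell+mk\le n$. Order $[n]$ uniformly at random, and let $I_j$ consist of the first $\ell+jk$ indices. Our *line* is the sequence of points $\boldsymbol Y_j\triangleq\boldsymbol Y(I_j)$ for $j=0,\dots,m$. Define the events
$$
E_j\triangleq\{\boldsymbol Y_{j-1}\in K,\ \boldsymbol Y_j\notin K\},\qquad E_j^*\triangleq E_j\cap\{\boldsymbol Y_j,\dots,\boldsymbol Y_m\notin K\}.
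$$
Here $E_j$ is an exit from $K$ at step $j$, and $E_j^*$ is an exit after which the line does not return. The following lemma, proved in §5.2, shows that an exit blocks the rest of the line with substantial probability.

**Lemma 2.** $\mathbb P(E_j^*)\ge\kappa\, m^{\kappa-1}\,\mathbb P(E_j)$ *for all $j\in\{1,\dots,m\}$.*

The events $E_j^*$ are disjoint, so the expected number of exits is at most $m^{1-\kappa}/\kappa$. Exits and entries alternate. Therefore
$$
\sum_{j=0}^{m-1}q(\ell+jk,k)\le\frac{2m^{1-\kappa}}\kappa+1\le\frac{3m^{1-\kappa}}\kappa. \tag{3}
$$

Now let $\mathcal J\subseteq\{0,\dots,n-k\}$ be an interval of $L$ integers. It is covered by $k$ progressions of step $k$, each with at most $1+L/k$ terms. Applying (3) to each progression gives
$$
\sum_{\ell\in\mathcal J}q(\ell,k)\le\frac{3k}\kappa\Big(1+\frac Lk\Big)^{1-\kappa}. \tag{4}
$$
By unimodality, $\{\ell:w_\ell>s\}$ is an interval for each $s$. Its size $L(s)$ satisfies $\int_0^{w^*}L(s)\,ds=1$. We obtain
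$$
\sum_\ell w_\ell\,q(\ell,k)\le\frac{3k}\kappa\int_0^{w^*}\Big(1+\frac{L(s)}k\Big)^{1-\kappa}ds\le\frac{3kw^*}\kappa\Big(1+\frac1{kw^*}\Big)^{1-\kappa}.
$$
The first inequality is (4) integrated over $s$, and the second is Jensen's inequality. If $kw^*\le1$, the right-hand side is at most $(6/\kappa)(kw^*)^\kappa$. If $kw^*>1$, the proposition is trivial. ∎

## 4. Proof of Theorem 2

### 4.1. The Upper Bound

Fix a convex set $K$, let $f=\mathbb 1_K$, and put $\delta=(\varepsilon/C)^{1/\kappa}/\sqrt n$, where we take $C\ge1$. We first approximate $f$ by functions of few coordinates, and then round those functions to a grid.

Let $f=\sum_{S\subseteq[n]}f_S$ be the orthogonal Efron–Stein decomposition, in which $f_S$ depends only on the coordinates in $S$. The operator $Rf(\boldsymbol y)\triangleq\mathbb E[f(\boldsymbol Y^\delta)\mid\boldsymbol Y=\boldsymbol y]$ multiplies $f_S$ by $(1-\delta)^{|S|}$. Set
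$$
d\triangleq\lceil\delta^{-1}\log(1/\varepsilon)\rceil,\qquad p\triangleq\sum_{|S|\le d}(1-\delta)^{|S|}f_S .
$$
Since $f$ takes values in $\{0,1\}$, we have $\|f-Rf\|_1=\mathrm{NS}_\delta(K)\le\varepsilon$. Also $\|Rf-p\|_2\le(1-\delta)^d\le\varepsilon$. Hence $\|f-p\|_1\le2\varepsilon$.

The learner draws $L=\lceil4n/\varepsilon\rceil$ feature vectors. On each axis, the observed values and the open intervals they delimit form at most $2L+1$ cells. Let $T$ denote conditional expectation with respect to the resulting product grid. Then
$$
\|f-Tf\|_1=\mathbb P\big(f(\boldsymbol Y)\ne f(\boldsymbol Y')\big),
$$
where $\boldsymbol Y'$ is redrawn within the grid cell of $\boldsymbol Y$.

Pass from $\boldsymbol Y$ to $\boldsymbol Y'$ one coordinate at a time. Given the grid, each intermediate vector has the law of $\boldsymbol Y$. A line parallel to axis $i$ meets $K$ in an interval, so $f$ can change at step $i$ only if $Y_i$ shares an open cell with an endpoint of that interval. The endpoints are independent of $Y_i$ and of the grid.

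If $Y_i$ shares an open cell with a given point, then among $L+1$ exchangeable values it is the unique nearest one to that point on one side. This has probability at most $2/(L+1)$. Averaging over the grid therefore gives
$$
\mathbb E\|f-Tf\|_1\le\frac{4n}{L+1}\le\varepsilon,\qquad\text{and so}\qquad \mathbb E\|f-Tp\|_1\le3\varepsilon .
$$

By independence, $Tp$ lies in the span of the indicators that specify the cells of at most $d$ coordinates. There are $N=(n/\varepsilon)^{O(d)}$ such indicators.

The learner now runs the $L^1$ regression of Kalai et al. (2008) on a fresh sample of size $\mathrm{poly}(N/\varepsilon)$. It minimizes the empirical absolute loss over this span by linear programming, and thresholds the minimizer at the empirically best level. A uniformly random threshold in $[0,1]$ has empirical error at most the absolute loss, which is at most that of $Tp$. The thresholded functions have VC dimension at most $N+1$. The expected error is thus at most
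$$
\mathbb E|Tp(\boldsymbol Y)-B|+\varepsilon\le\mathbb P(f(\boldsymbol Y)\ne B)+4\varepsilon .
$$
Taking the infimum over $K$ and rescaling $\varepsilon$ proves part (a). ∎

### 4.2. The Lower Bound

We use the random polytopes of Nazarov (2003), as Klivans et al. (2008) do for Gaussian features. Constants here depend on $\mu$, and $n$ is large. After an affine change of variable, $\mu$ has mean 0 and variance 1. With $A\triangleq4\,\mathbb EY_1^4$, Markov's inequality shows that
$$
G\triangleq\big\{\boldsymbol y:\ \big||\boldsymbol y|^2-n\big|\le A\sqrt n,\ \|\boldsymbol y\|_\infty\le(An)^{1/4}\big\}
$$
has probability at least $\frac12$.

Let $\bar\Phi$ be the standard Gaussian tail function, and set $\theta=\bar\Phi(n^{1/4})$ and $N=\lceil1/\theta\rceil$. For independent standard Gaussian vectors $\boldsymbol g_1,\dots,\boldsymbol g_N$, let $H_j\triangleq\{\boldsymbol y:\boldsymbol g_j\cdot\boldsymbol y>n^{3/4}\}$. Let $P_j$ be the set of points of $G$ that lie in $H_j$ and in none of the other half-spaces. Write $w_j$ for its probability under the law of $\boldsymbol Y$, and put $W=\sum_jw_j$.

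For $\boldsymbol y\in G$ we have $n^{3/2}/|\boldsymbol y|^2=\sqrt n+O(1)$. Hence $\mathbb P(\boldsymbol y\in H_j)$ is within a constant factor of $\theta$, and $\boldsymbol y$ lies in exactly one half-space with probability bounded below. Thus $\mathbb EW\ge2c_1$ for some $c_1>0$.

For independent copies $\boldsymbol Y,\tilde{\boldsymbol Y}$, we have $\mathbb E\sum_jw_j^2\le N\,\mathbb P(\boldsymbol Y,\tilde{\boldsymbol Y}\in G\cap H_1)$. We split this event into two cases.

- **The case $\boldsymbol Y\cdot\tilde{\boldsymbol Y}\le n/2$.** Here $|\boldsymbol Y+\tilde{\boldsymbol Y}|^2\le3n+O(\sqrt n)$. The conditional probability that $\boldsymbol g_1\cdot(\boldsymbol Y+\tilde{\boldsymbol Y})>2n^{3/4}$ is therefore $O(e^{-2\sqrt n/3})$, while $N=O(n^{1/4}e^{\sqrt n/2})$.
- **The case $\boldsymbol Y\cdot\tilde{\boldsymbol Y}>n/2$.** On $G\times G$, the product $Y_i\tilde Y_i$ equals $\min\{Y_i\tilde Y_i,\sqrt{An}\}$. These truncated variables are independent, with mean at most 0 and second moment at most 1. By Bernstein's inequality, this case has probability $e^{-\Omega(\sqrt n)}$. The conditional probability of $\boldsymbol Y\in H_1$ is $O(1/N)$.

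Hence $\mathbb E\sum_jw_j^2\le e^{-2c_2\sqrt n}$ for some $c_2>0$. It follows that $W-e^{c_2\sqrt n}\sum_jw_j^2$ has expectation at least $c_1$. Since $W\le1$, we can fix half-spaces with
$$
W\ge c_1\qquad\text{and}\qquad\sum_jw_j^2\le e^{-c_2\sqrt n}.
$$

Let the target be $K=\bigcap_{j\in\sigma}H_j^c$ for a uniformly random $\sigma\subseteq[N]$. The errors of a fixed classifier on the sets $P_j$ are independent, lie in $[0,w_j]$, and have means $w_j/2$. By Hoeffding's inequality, its total error is at most $W/4$ with probability at most $\exp(-W^2/(8\sum_jw_j^2))$.

Once its randomness and the locations of its examples are fixed, an algorithm that sees $s$ labels has at most $2^s$ possible outputs. Success with probability $\frac12$ therefore requires
$$
(s+1)\log2\ge\frac{W^2}{8\sum_jw_j^2}. \tag{5}
$$
This proves part (b) with $\varepsilon_0=c_1/4$. ∎

## 5. Omitted Proofs from §3

### 5.1. Proof of Proposition 1

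We first reduce the construction to a weaker one. Suppose a random lottery $\Lambda^\circ$, with mean $Z^\circ$ and outcome $X^\circ$, has two properties:

- The laws $\alpha$ of $Z^\circ$ and $\beta$ of $X^\circ$ are both at most $A\mu$, where $A>1$.
- For some $b\in(0,1]$ and all $g$, we have $\mathbb E(g(X^\circ)-g(Z^\circ))^2\ge b\operatorname{Var}_\mu(g)$.

With probability $1/A$, use $\Lambda^\circ$. Otherwise, use a point mass whose location is drawn from the nonnegative measure $\mu-(\alpha+\beta)/(2A)$, normalized. This is a $\lambda$-split with $\lambda=b/(2A)$. Adding point masses to a family of lotteries does not affect its fairness.

*Laws satisfying Assumptions 2 and 3.* Choose $s\le t$ such that $(-\infty,s)$, $M\triangleq[s,t]$ and $(t,\infty)$ all have positive mass. Let $\mu_-$ and $\mu_+$ be $\mu$ conditioned on the first and the last of these sets. Their means satisfy $x_-<s$ and $x_+>t$. Draw $Z^\circ$ from $\mu$ conditioned on $M$, and set
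$$
\Lambda^\circ\triangleq\pi\mu_++(1-\pi)\mu_-,\qquad\pi\triangleq\frac{Z^\circ-x_-}{x_+-x_-}.
$$
This lottery has mean $Z^\circ$, and $\pi\in[\pi_0,1-\pi_0]$ for a constant $\pi_0>0$. We can take $1/A$ to be the smallest of the three masses.

Let $w=\mu(M)$. Write $m_1,m_2$ and $v_1,v_2$ for the conditional means and variances of $g$ on $M$ and on $M^c$. Since $\Lambda^\circ\ge\pi_0\,\mu|_{M^c}$, we have
$$
\begin{aligned}
\mathbb E(g(X^\circ)-g(Z^\circ))^2&\ge\pi_0(1-w)\big(v_1+v_2+(m_1-m_2)^2\big)\\
&\ge\pi_0(1-w)\operatorname{Var}_\mu(g).
\end{aligned}
$$
The last inequality holds because $\operatorname{Var}_\mu(g)=wv_1+(1-w)v_2+w(1-w)(m_1-m_2)^2$.

It remains to check fairness. The variances of these lotteries are at least $\pi_0^2(x_+-x_-)^2$, and their fourth central moments are bounded by Assumption 2. Hence there is $D\ge3$ such that each fourth central moment is at most $D$ times the squared variance.

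Let $S$ be a linear combination of independent centered outcomes, with variance $\sigma^2>0$. Expanding the fourth power gives $\mathbb ES^4\le D\sigma^4$, and Hölder's inequality gives $\mathbb E|S|\ge\sigma/\sqrt D$. Since
$$
\tfrac12\mathbb E|S|=\mathbb E\max\{S,0\}\le\sigma\,\mathbb P(S>0)^{1/2},
$$
we have $\mathbb P(S>0)\ge1/(4D)$. If $\sigma=0$, then $S=0$. The family is thus $\frac1{4D}$-fair.

For the uniform law on $\{-1,0,1\}$, take $s=t=0$. The lottery is then symmetric.

*Laws with a unimodal density $h$.* Draw $U_1,U_2$ independently from $\mu$, and let $\Lambda^\circ$ be uniform on $\{U_1,U_2\}$. This lottery is symmetric about $Z^\circ=(U_1+U_2)/2$, and $X^\circ$ has law $\mu$. Unimodality gives $\min\{h(z-u),h(z+u)\}\le h(z)$. The density of $Z^\circ$ therefore satisfies
$$
4\int_0^\infty h(z-u)h(z+u)\,du\le4h(z)\int_0^\infty\big(h(z-u)+h(z+u)\big)du=4h(z).
$$
Moreover,
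$$
2\operatorname{Var}_\mu(g)=\mathbb E(g(U_1)-g(U_2))^2\le4\,\mathbb E(g(X^\circ)-g(Z^\circ))^2 .
$$
We can thus take $A=4$ and $b=\frac12$, which gives $\lambda=\frac1{16}$. ∎

### 5.2. Proofs of the Lemmas

*Proof of Lemma 1.* The pairs $(Y_i(F),Y_i(F'))$ are independent. Each is exchangeable with marginal $\mu_i$, so it defines a self-adjoint Markov operator $T_i$ on $L^2(\mu_i)$. By property 1 of a split,
$$
\langle g,T_ig\rangle=\|g\|_2^2-\frac\eta2\,\mathbb E(g(X_i)-g(Z_i))^2 .
$$
The expectation is at most $4\|g\|_2^2$ and $\eta\le\frac12$, so $T_i\succeq0$. By property 2,
$$
\langle g,T_ig\rangle\le\|g\|_2^2-\delta\operatorname{Var}_{\mu_i}(g)=\langle g,R_ig\rangle,
$$
where $R_ig\triangleq(1-\delta)g+\delta\int g\,d\mu_i$ is the redrawing operator.

Tensor products preserve the order of positive semidefinite operators, so $\bigotimes_iT_i\preceq\bigotimes_iR_i$. The two sides of the lemma are $2(\mathbb Ef-\langle f,\bigotimes_iR_i\,f\rangle)$ and $2(\mathbb Ef-\langle f,\bigotimes_iT_i\,f\rangle)$, and the claim follows. ∎

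*Proof of Lemma 2.* We use the following identity of Spitzer (1956, Theorem 2.2). For real numbers $d_1,\dots,d_r$ and a uniformly random permutation $\tau$ of $[r]$, the random variables
$$
\max_{0\le s\le r}\ \sum_{u\le s}d_{\tau(u)}\qquad\text{and}\qquad\sum_{\text{cycles }c\text{ of }\tau}\max\Big\{0,\sum_{u\in c}d_u\Big\}
$$
have the same law. Apply this to $-d_1,\dots,-d_r$ and compare the probabilities of the value zero. We find that all partial sums in a random order are nonnegative with the same probability as all cycle sums are.

The lemma is trivial for $j=m$, so let $r=m-j\ge1$. Condition on all the lotteries, on $I_0,\dots,I_j$, and on $(X_i)_{i\in I_j}$. These data determine whether $E_j$ occurs. Suppose it does, and let $\boldsymbol a$ be $\boldsymbol Y_j$ minus its nearest point in $K$. Then the half-space $\{\boldsymbol y:\boldsymbol a\cdot\boldsymbol y\ge\boldsymbol a\cdot\boldsymbol Y_j\}$ is disjoint from $K$. Hence $E_j^*$ occurs whenever all partial sums of
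$$
D_u\triangleq\sum_{i\in I_{j+u}\setminus I_{j+u-1}}a_i(X_i-Z_i),\qquad u=1,\dots,r,
$$
are nonnegative.

The remaining blocks form a uniformly random sequence of disjoint $k$-sets, so $D_1,\dots,D_r$ are exchangeable. By Spitzer's identity, it suffices to bound from below the probability that all their cycle sums under an independent permutation $\tau$ are nonnegative.

Condition further on the blocks and on $\tau$. The cycle sums involve disjoint sets of coordinates, so they are independent. Each is nonnegative with probability at least $\kappa$, by fairness. The required probability is therefore at least
$$
\mathbb E\,\kappa^{\#\text{cycles of }\tau}=\prod_{u=1}^r\frac{u-1+\kappa}u\ge\kappa\prod_{u=2}^r\Big(1-\frac1u\Big)^{1-\kappa}=\kappa\,r^{\kappa-1}\ge\kappa\,m^{\kappa-1}.
$$
The first equality is the generating function for the number of cycles, and the first inequality is Bernoulli's. ∎

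## Appendix A. Necessity of the Assumptions

**Example 2 (dependence).** Let $\boldsymbol Y$ be uniform on the unit sphere, with $n\ge2$. The union of the open unit ball with any subset of the sphere is convex. The argument for (5) applies to any partition of the sphere into pieces of equal measure, so no finite sample size suffices.

**Example 3 (two points).** Let $\mu$ have two atoms, of masses $\pi$ and $1-\pi$. Every subset of the support of $\boldsymbol Y$ is cut out by its convex hull. Taking the $P_j$ in (5) to be single points gives a lower bound of order $(\pi^2+(1-\pi)^2)^{-n}=2^{\Omega(n)}$.

**Example 4 (heavy tails).** Choose integers $n_1=256<n_2<\cdots$ so that $\eta_j\triangleq n_j^{-1/4}$ satisfies $\eta_{j+1}\le\min\{\eta_j/2,\,1/(jn_j)\}$. Set $x_1=1$ and $x_j=4n_jx_{j-1}$. Let $\mu$ put mass $\eta_j$ at $x_j$ and its remaining mass at 0.

Take $n=n_j$. With probability at least $1-2/j$, no coordinate exceeds $x_j$. In that case $\boldsymbol Y/x_j$ is within $\ell_1$-distance $\frac14$ of the vertex of $\{0,1\}^n$ that marks the coordinates equal to $x_j$.

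Let $K/x_j$ be the closed $\ell_1$-neighborhood of radius $\frac14$ of the convex hull of the even vertices. Odd vertices are at distance at least 1 from that hull, so membership in $K$ computes the parity of the marks. For $\delta=n^{-2/3}$ we have $\delta\eta_jn\to\infty$, and hence $\mathrm{NS}_\delta(K)\to\frac12$. Since $\delta\sqrt n\to0$, the bound (2) fails.

## Appendix B. Balls in Place of Half-Spaces

The neighborhoods in Chen et al. (2024) are bounded, so it is natural to ask how large they must be for the exponent $\frac14$ to persist. We answer this for Euclidean balls and the standard Gaussian measure $\gamma$. For a nonempty set $A\subseteq\mathbb R^n$, define
$$
A_t\triangleq\{\boldsymbol y:\operatorname{dist}(\boldsymbol y,A)\le t\},\qquad\Gamma(n,r)\triangleq\sup_A\ \limsup_{h\downarrow0}\frac{\gamma(A_{r+h})-\gamma(A_r)}h .
$$
Jog (2021) gave an upper bound on $\Gamma(n,r)$ that is exponential in $n$. Nayar (2021) improved it to $18n\max\{\sqrt n,1/r\}$ and gave a lower bound of order $n^{1/4}$ for $r=1$.

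**Theorem 3.** *There is an absolute constant $c>0$ such that, for all $n\ge2$ and $r>0$,*
$$
c\,\big(n/r+n^{1/4}\big)\le\Gamma(n,r)\le5\big(n/r+n^{1/4}\big).
$$

*Proof.* We count along rays, as Kneser (1951) does for Lebesgue measure. Let $\psi$ be the Gaussian density, and first let $A$ be finite. The ray from $\boldsymbol a\in A$ in direction $\boldsymbol\theta$ stays in the Voronoi cell of $\boldsymbol a$ up to a distance $\ell=\ell(\boldsymbol a,\boldsymbol\theta)\le\infty$. In polar coordinates, $t\mapsto\gamma(A_t)$ has density
$$
\rho(t)=t^{n-1}\sum_{\boldsymbol a\in A}\int_{S^{n-1}}\mathbb 1\{t<\ell\}\,\psi(\boldsymbol a+t\boldsymbol\theta)\,d\boldsymbol\theta .
$$
Since $\psi\ge0$, each ray satisfies, for $0<s<t$,
$$
\mathbb 1\{t<\ell\}\psi(\boldsymbol a+t\boldsymbol\theta)\le\mathbb 1\{s<\ell\}\psi(\boldsymbol a+s\boldsymbol\theta)+\int_s^t\mathbb 1\{u<\ell\}\,\boldsymbol\theta\cdot\nabla\psi(\boldsymbol a+u\boldsymbol\theta)\,du .
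$$
Summed over all rays, the last integrand is $u^{1-n}$ times the flux of $\nabla\psi$ through $\partial A_u$. By the divergence theorem, this flux equals
$$
\int_{A_u}\Delta\psi\le\frac12\int\big||\boldsymbol y|^2-n\big|\,d\gamma\le\sqrt n,
$$
where we used $\int\Delta\psi=0$. Hence
$$
\rho(t)\le(t/s)^{n-1}\big(\rho(s)+\sqrt n\,(t-s)\big).
$$

Let $t\ge r$ and $h=\frac12\min\{r/n,n^{-1/4}\}$. For $s\in[t-h,t]$ we have $(t/s)^{n-1}\le2$. Averaging over these $s$ and using $\int\rho\le1$ gives
$$
\rho(t)\le\frac2h+\sqrt n\,h\le5\big(n/r+n^{1/4}\big).
$$
Thus $t\mapsto\gamma(A_t)$ is Lipschitz on $[r,\infty)$ with this constant.

For general $A$, take finite sets increasing to a dense subset of $A$. The Lipschitz bound passes to $t\mapsto\gamma(\operatorname{dist}(\cdot,A)<t)$. This function is then continuous on $[r,\infty)$, so it equals $\gamma(A_t)$ there. This proves the upper bound.

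For the lower bound, first let $A$ be a Poisson process with one point per ball of radius $r$ on average. Then $\mathbb E\gamma(A_t)=1-e^{-(t/r)^n}$, whose derivative at $t=r$ is $n/(er)$. The difference quotients are uniformly bounded by the upper bound just proved, so the reverse Fatou lemma gives $\Gamma(n,r)\ge n/(er)$.

Second, Nazarov (2003) constructed convex bodies $K$ with Gaussian surface area $\Omega(n^{1/4})$. For $A=\{\boldsymbol y:\operatorname{dist}(\boldsymbol y,K)\ge r\}$, the set $A_r$ is the closure of the complement of $K$, and it has the same surface area as $K$. Hence $\Gamma(n,r)=\Omega(n^{1/4})$. Averaging the two lower bounds completes the proof. ∎
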